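\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\Ir}{\mathcal{I}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\Kr}{\mathcal{K}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Universality and the Density Conjecture\\ for Activated Random Walks in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the density conjecture for Activated Random Walks on $\Z^d$, for every dimension, sleep rate and finite-range jump distribution.
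A large box retains density $\min\{\zeta,\zeta_c\}$ from an ergodic active state of density $\zeta$, and the stationary density of the driven-dissipative chain tends to $\zeta_c$.
The same $\zeta_c$ is the threshold for ergodic states in which only a small fraction of the particles start active.
For simple random walk we also show that a point source spreads over a ball of density $\zeta_c$ and, when $d\le3$, that light-tailed i.i.d.\ states are explosive at $\zeta_c$ itself.
\end{abstract}

\section{Introduction}

A slowly driven sandpile is expected to find its critical point by itself~\cite{BTW}.
The explanation proposed in~\cite{DMVZ} is that it settles at the density where the corresponding conservative system has an ordinary phase transition.
This prediction, the \emph{density conjecture}, fails for the Abelian sandpile~\cite{FLW}.
For Activated Random Walks (ARW) it has been proved on the line~\cite{HJJ,Forien25}, by arguments specific to dimension one.

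Rolla, Sidoravicius and Zindy~\cite{RSZ} showed that the conservative ARW on $\Z^d$ has a single critical density $\zeta_c$: a spatially ergodic configuration of active particles with density $\zeta$ is a.s.\ stabilizable if $\zeta<\zeta_c$ and a.s.\ explosive if $\zeta>\zeta_c$.
They presented this as a possible step towards the density conjecture.
Their theorem does not say how much mass an explosive state loses, what happens when some particles start asleep, or what happens at $\zeta_c$.

In this paper we answer the first two questions in every dimension, which proves the density conjecture.
We answer the third for simple random walk and light-tailed i.i.d.\ states in dimensions $d\le3$.

\paragraph{Universality and self-organized criticality.}

Fix $d\ge1$, a sleep rate $0<\lambda<\infty$, and a finitely supported jump distribution $p$ whose support generates the group $\Z^d$.
Active particles jump at rate $1$ according to $p$, and fall asleep at rate $\lambda$ when alone.
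A sleeping particle wakes up when another particle reaches its site.
To stabilize a finite set is to run this dynamics until no active particle remains in it, discarding those which leave.
A step of the \emph{driven-dissipative chain} on $\Lambda_n=\{1,\dots,n\}^d$ adds an active particle at a uniform site and stabilizes $\Lambda_n$.
Formal definitions are in \S\ref{sec:def}.

\begin{theorem}\label{thm:density}
The following limits hold in probability as $n\to\infty$.
\begin{enumerate}[(i)]
\item The density of a stationary sample of the driven-dissipative chain on $\Lambda_n$ tends to $\zeta_c$.
\item For an ergodic configuration of active particles with density $\zeta\in[0,\infty]$, the density left in $\Lambda_n$ after stabilizing $\Lambda_n$ tends to $\min\{\zeta,\zeta_c\}$.
\item For the chain started empty, the density after $\lfloor tn^d\rfloor$ steps tends to $\min\{t,\zeta_c\}$.
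\end{enumerate}
\end{theorem}

The next result removes the hypothesis of~\cite{RSZ} that all particles start active.

\begin{theorem}\label{thm:sleep}
Let $\eta_0$ be an ergodic configuration of active and sleeping particles with density $\zeta$.
If $\zeta<\zeta_c$, it is a.s.\ stabilizable.
If $\zeta>\zeta_c$ and active particles have positive density, it is a.s.\ explosive.
If $\zeta>\zeta_c$ and $p$ has mean zero, then for almost every $\eta_0$, waking any single particle gives a configuration which is explosive with positive probability.
\end{theorem}

Our last two results concern simple random walk, for which $\zeta_c>0$ by~\cite{ST17,ST18}.

\begin{theorem}\label{thm:critical}
Let $p$ be simple random walk and $d\le3$.
A non-constant i.i.d.\ configuration of active particles with density $\zeta_c$ and a finite exponential moment is a.s.\ explosive.
\end{theorem}

\begin{theorem}\label{thm:ball}
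Let $p$ be simple random walk and $d\ge1$.
Stabilize $N$ active particles placed at the origin, using the same instructions for all $N$.
Almost surely, for every $\epsilon\in(0,1)$ and all large $N$, the set of visited sites contains the lattice points of the centered Euclidean ball of volume $(1-\epsilon)N/\zeta_c$, and is contained in the one of volume $(1+\epsilon)N/\zeta_c$.
\end{theorem}

Unlike~\cite{RSZ}, we do not treat unbounded jumps.
The behavior at $\zeta_c$ remains open for $d\ge4$, and we do not obtain the exponential tail bounds known on the line.

\paragraph{Heuristics for the proofs.}

Think of the odometer as a surface whose Laplacian is the change in particle density.
Suppose the stationary state has density above $\rho$ in some region.
Subtracting a suitable function from the odometer that produces it leaves a bowl-shaped odometer which is stable for a configuration of density $\rho$.
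Overlapping bowls keep the true odometer below their rims, and iterating this over scales gives $\rho\le\zeta_c$.

This works only if bowls exist with probability close to one, so the stationary odometer has to be concentrated.
We show that resampling all the instructions of a block has less effect than adding a few particles per site near that block.
The effect of added particles on the stationary odometer is known exactly in law, and an inequality for influences then gives concentration.

\paragraph{Mathematical overview.}

That subcritical i.i.d.\ states lose no macroscopic mass was shown in~\cite{RT}, and the converse for $d=1$ in~\cite{Forien24}.
For simple random walk on $\Z$, the stationary and point-source densities were identified with $\zeta_c$ in~\cite{HJJ}, and Theorem~\ref{thm:density}(iii) was proved in~\cite{HJJhockey}.
The proof in~\cite{Forien25} also covers biased nearest-neighbor jumps.
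See~\cite{HJJM,JJM} for finer results on $\Z$, and~\cite{JKM} for the complete graph.
For $d\ge2$, Theorem~\ref{thm:density}(i),(iii) and Theorem~\ref{thm:ball} appear as conjectures in~\cite{LS}.
Theorem~\ref{thm:sleep} addresses conjectures from~\cite{Rolla}, proved for simple random walk on $\Z$ in~\cite{BHS,FHJMRR}.
Non-fixation at $\zeta_c$ was conjectured in~\cite{DRS}.
To our knowledge it was established on lattices only for totally asymmetric jumps on $\Z$ and for $\lambda=\infty$, see~\cite{CRS}, so Theorem~\ref{thm:critical} is new for $d=1$ as well.

Several of our tools are borrowed.
Lemma~\ref{lem:embed} is a quantitative form of the embedding in~\cite{RSZ}.
Martingales like that of Lemma~\ref{lem:track} are familiar from internal DLA~\cite{JLS}.
Multi-scale analysis was applied to the ARW in~\cite{ST17}, and supersolutions and finite-size criteria were used for random interfaces in~\cite{DDS,BT}.
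Lemma~\ref{lem:infl} adapts~\cite{BKKKL,Keller}.
The proof of Theorem~\ref{thm:sleep} follows the nucleation scheme of~\cite{BHS,FHJMRR}, with the preemptive waking of~\cite{HJJM}.

\section{Definitions and tools}\label{sec:def}

This section sets up the site-wise representation and collects estimates on random walks, odometers and influences.
Constants $c,C>0$ may depend on $d,p,\lambda$ and on parameters being held fixed, but not on the scale $r$.
An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-r^c}$.
The origin is $o$.

\paragraph{Site-wise representation.}

We use the standard instruction stacks~\cite{RS,Rolla}, indexed by jumps only.
The field $\Ir$ consists of independent \emph{jumps} $\tau^{x,j}$, $j\ge1$, with $\PP(\tau^{x,j}=y)=p(y-x)$, and \emph{marks} $s^{x,j}$, $j\ge0$, which are Bernoulli with mean $\frac{\lambda}{1+\lambda}$.
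The mark $s^{x,j}$ records whether the stack at $x$ has a sleep instruction between jumps $j$ and $j+1$.
A configuration $\eta:\Z^d\to\N_0$ counts particles, and random configurations are independent of $\Ir$.
A particle initially asleep at $x$ is encoded by overwriting $s^{x,0}$ with $1$; this occurs only in the proof of Theorem~\ref{thm:sleep}.

An \emph{odometer} $u:\Z^d\to\N_0$ turns $\eta$ into
\[
\eta[u](x)=\eta(x)-u(x)+\#\{(y,j):1\le j\le u(y),\ \tau^{y,j}=x\}.
\]
It is \emph{stable at $x$} if $\eta[u](x)\le s^{x,u(x)}$.
\emph{Toppling} $x$ increases $u(x)$ by one, and is \emph{legal} if $u$ was not stable at $x$.
These are the usual rules, since two or more particles ignore sleep instructions, and a lone particle reaches the next jump exactly when the current mark is $0$.

For finite $V$, let $\partial V$ be the set of $y\notin V$ with $p(x-y)>0$ for some $x\in V$.

\begin{lemma}[Least action]\label{lem:least}
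Let $w$ be stable on $V$ for $\eta$.
Let $v$ be the odometer of a finite sequence whose topplings in $V$ are legal for some $\eta'\le\eta$.
If $v\le w$ on $\partial V$, then $v\le w$ on $V$.
\end{lemma}

\begin{proof}
Just before the sequence first exceeds $w$ at some $x\in V$, its odometer $v'$ satisfies $v'\le w$ on $V\cup\partial V$ and $v'(x)=w(x)$.
Then $\eta'[v'](x)\le\eta[w](x)\le s^{x,v'(x)}$, so that toppling is not legal.
\end{proof}

Given $b:\partial V\to\N_0$, topple each $y\in\partial V$ exactly $b(y)$ times, then topple legally in $V$ until $V$ is stable.
The result $u^\eta_{V,b}$ is the least odometer which is stable on $V$ and at least $b$ on $\partial V$.
Write $u_V^\eta=u^\eta_{V,0}$, which increases with $\eta$ and $V$.
Let $\sigma_V^\eta\in\{0,1\}^V$ be the final configuration and $|\sigma^\eta_V|$ its number of particles.
We will combine local bounds as follows: for an integer $H\ge1$ and finite $\Lambda$,
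\begin{equation}\label{eq:glue}
\text{if each $x\in\Lambda$ lies in a finite set $Q$ with $u^\eta_{Q,H}(x)<H$, then $\max u^\eta_\Lambda<H$.}
\end{equation}
Otherwise, stop the stabilization of $\Lambda$ when its odometer first reaches $H$, and apply Lemma~\ref{lem:least} at that site.

We call $\eta$ \emph{stabilizable} if $u^\eta=\sup_Vu^\eta_V$ is finite everywhere, and \emph{explosive} if it is infinite everywhere.
For an ergodic initial state, with or without sleeping particles, one of the two holds a.s.
Indeed, each step of $p$ a.s.\ translates the set $\{u^\eta=\infty\}$ into itself, hence by stationarity onto itself.

\paragraph{Shifted instructions.}

A \emph{procedure} topples sites one at a time, legally or not, without looking at unused jumps.
It may use extra independent randomness.
Suppose it does not look at marks either, and a.s.\ stops with a finite odometer $h$.
Then the shifted field $\tilde\Ir=(\tau^{x,h(x)+j},s^{x,h(x)+j})$ has the law of $\Ir$, and is independent of $h$, of the extra randomness and of the deleted instructions.
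A tilde denotes a quantity computed with $\tilde\Ir$.
Note that $h+w$ is stable for $\eta$ exactly where $w$ is stable for $\eta[h]$ under $\tilde\Ir$.

Let $h_\chi$ be the odometer obtained by walking the particles of a configuration $\chi$ out of $V$, one by one.
By Lemma~\ref{lem:least},
\begin{equation}\label{eq:force}
u_V^{\eta+\chi}\le h_\chi+\tilde u_V^\eta,\qquad\text{with equality if $\eta\ge1$ on $V$,}
\end{equation}
because in that case all the topplings are legal.
So for every $\eta\ge1$ the configuration $\sigma_V^\eta$ has the law of $\sigma_V:=\sigma_V^1$.
This law is the stationary distribution of the driven-dissipative chain~\cite{LL}.
Counting exits in~\eqref{eq:force} gives the known fact that $|\sigma_V^\eta|$ is stochastically increasing in $\eta$, see~\cite{Forien25}.
In particular it is dominated by $|\sigma_V|$.

\paragraph{Random walk estimates.}

Let $X$ be the continuous-time reversed walk, with generator $\Delta f(x)=\sum_vp(v)[f(x-v)-f(x)]$, and let $T_V$ be its exit time from $V$.
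Put
\[
G_V\phi(x)=E_x\int_0^{T_V}\phi(X_t)\,\dd t,\qquad g_V=G_V1,\qquad \Ha_Vb(x)=E_x\,b(X_{T_V}).
\]
Thus $\Delta G_V\phi=-\phi$ on $V$, and $f=\Ha_Vf-G_V\Delta f$ for every $f$.
The kernel $G_V(y,x)=G_V\delta_y(x)$ is the mean number of visits to $x$ by a $p$-walk started at $y$ and killed outside $V$.
Let $\Gamma_V=\max_xG_V(x,x)$.
A walk which hits $z$ visits it a geometric number of times with mean at most $\Gamma_V$, so
\begin{equation}\label{eq:mgf}
\E h_\chi(z)=G_V\chi(z),\qquad
\E e^{\kappa h_\chi(z)}\le\exp\{(\kappa+C\kappa^2\Gamma_V)G_V\chi(z)\}\quad\text{for }|\kappa|\le c/\Gamma_V.
\end{equation}

Let $\mu$ be the mean of $p$.
Write $x=\ell(x)\mu+x^\perp$ with $x^\perp\perp\mu$, taking $\ell=0$ if $\mu=0$.
Then $\|x\|=\max\{|\ell(x)|^{1/2},|x^\perp|\}$ satisfies the triangle inequality.
A \emph{ball} is a set $Q_r(x)=\{y\in\Z^d:\|y-x\|\le r\}$ with $x\in\mathbb R^d$, and $Q_r=Q_r(o)$.
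For large $r$ its size is of order $r^d$ if $\mu=0$, and $r^{d+1}$ otherwise.

We say that $V$ \emph{has scale $r$} if $|V|\le r^K$ and $g_V\le Kr^2$.
We fix $K$ so that, for large $r$, this holds for balls of radius $r$, and for $\Lambda_n$ with $r=n$ if $\mu=0$ and $r=\sqrt n$ otherwise.
This is possible by optional stopping of the martingale $|X_t|^2-ct$ or $\ell(X_t)+t$.
The same bound on exit times holds for the $p$-walk.

\begin{lemma}\label{lem:walk}
Let $M,\delta>0$. There are $\kappa,\delta'>0$ such that, for large $r$ and $1\le a\le r$:
\begin{enumerate}[(a)]
\item $P_o(\sup_{s\le t}\|X_s\|>a)\le Ct/a^2$. In particular, $g_V(x)\ge ca^2$ if $Q_a(x)\subseteq V$.
\item If $V$ has scale $r$ and $B$ is a ball of radius $a$, then $G_V\I_B\le Car$. In particular, $\Gamma_V\le Cr$.
\item If $Q'\subseteq Q$ are concentric balls of radii $r-a$ and $r$, then $G_Q\I_{Q\setminus Q'}\le Car$.
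\item If $x\in\Z^d$, $|f|\le Mr^2$ on $\Z^d$ and $|\Delta f|\le M$ on $Q_r(x)$, then $|f-f(x)|\le\delta r^2$ on $Q_{\kappa r}(x)$.
\item If $Q$ is a ball of radius $r$, $|\phi|\le M$ and $\sum_Q|G_Q\phi|\le\delta'r^2|Q|$, then $\|G_Q\phi\|_\infty\le\delta r^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $X_t=X_0-\sum_vvN_v(t)$, with independent Poisson processes $N_v$ of rates $p(v)$.
For (a), apply Doob's inequality to $X^\perp$ and Markov's inequality to the number of jumps.

If $\mu\ne0$, the expected time that $\ell(X)$ spends in an interval of length $l\ge1$ is at most $Cl$, which gives (b).
If $\mu=0$, conditioning on all but one $N_v$ gives $P_y(X_t\in B)\le Ca/\sqrt t$.
By the Markov property at $t/2$ we get $P_x(X_t\in B,\,t<T_V)\le Ce^{-ct/r^2}a/\sqrt t$, and (b) follows by integration.

In (c), the part of $Q\setminus Q'$ where the constraint on $\ell$ fails lies in two slabs of width $2ar$, which are handled as above.
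On the remaining part $g_Q\le Car$, by optional stopping of $|X^\perp_t|^2-ct$, measured from the center.

For (d), let $\|y-x\|\le\kappa r$, $t=\epsilon r^2$ and $t'=t+\ell(y-x)$, where $\kappa^2<\epsilon/2$ and $\epsilon$ is small.
By Dynkin's formula and (a), $f(x)=E_xf(X_t)+O(\epsilon r^2)$ and $f(y)=E_yf(X_{t'})+O(\epsilon r^2)$.
Since the support of $p$ generates $\Z^d$, we can write $y-x=\sum_vk_vv$ over this support, with integers $k_v=\ell(y-x)p(v)+O(\kappa r+1)$.
For fixed $\epsilon$, the local limit theorem shows that $N_v(t')-k_v$ and $N_v(t)$ are arbitrarily close in total variation when $\kappa$ is small and $r$ is large.
This proves (d).

For (e), take $a=\epsilon r$ in (c).
If $\delta'$ is small, (d) at scale $a$ forces $|G_Q\phi|\le\delta r^2/2$ on $Q'$.
Stopping the walk when it enters $Q'$ extends the bound to $Q$, at the cost of $CM\epsilon r^2$.
\end{proof}

Set $\beta=2-d/2$ for simple random walk with $d\le3$, and $\beta=5/3$ in all other cases.
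The sharper value is needed only for Theorem~\ref{thm:critical}.

\begin{lemma}\label{lem:iid}
Let $Q$ be a ball of radius $r$, and let $\xi$ be an i.i.d.\ configuration with mean $\rho$ and $\E e^{\alpha\xi(o)}\le2$ for some $\alpha>0$.
Then $\Gamma_Q\le Cr^{\beta-1/3}$ and $\PP(\|G_Q(\xi-\rho)\|_\infty>tr^\beta)\le Ce^{-ct}$, with constants that depend on $\xi$ only through $\alpha$.
\end{lemma}

\begin{proof}
We have $\Gamma_Q\le Cr$, and $\Gamma_Q\le C\log r$ for simple random walk with $d\ge2$.
By Bernstein's inequality, $\sum_yc_y(\xi(y)-\rho)$ has exponential tails on the scale $(\sum c_y^2)^{1/2}$.
Since $\sum_yG_Q(y,x)^2\le Cr^3$, a union bound settles the case $\beta=5/3$.

Otherwise let $\mathsf g$ be the fundamental solution, with $\Delta\mathsf g=-\delta_o$ and gradient $O((1+|x|)^{1-d})$, see~\cite[Ch.~4]{LawlerLimic}.
Put $Y(x)=\sum_{y\in Q}\mathsf g(x-y)(\xi(y)-\rho)$, so that $G_Q(\xi-\rho)=Y-\Ha_QY$.
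For $x,x'\in Q\cup\partial Q$ the gradient bound gives
$\sum_{y\in Q}(\mathsf g(x-y)-\mathsf g(x'-y))^2\le Cr^{2\beta}|x-x'|/r$.
Thus increments of $Y$ over distance $2^{-k}r$ have exponential tails on the scale $2^{-k/2}r^\beta$, and dyadic chaining gives the stated bound for the oscillation of $Y$.
\end{proof}

\paragraph{Tracking and embedding.}

For an odometer $u$ supported on $V\cup\partial V$, define
\[
\bar u=\Ha_Vu+G_V(\eta-\eta[u]).
\]
For $0<A\le H$, let $\varepsilon_V(A,H)=2|V|\exp\{-A^2/(6\Gamma_VH)\}$.

\begin{lemma}\label{lem:track}
Let $u_0=0,u_1,\dots$ be the odometers of a procedure acting in $V\cup\partial V$.
Except with probability $\varepsilon_V(A,H)$, we have $|u_t-\bar u_t|<A$ on $V$ at every time $t$ with $\max u_t\le H$.
\end{lemma}

\begin{proof}
Fix $x\in V$ and let $\psi=G_V(\cdot,x)$.
A toppling that sends a particle from $y$ to $z$ changes $u_t(x)-\bar u_t(x)$ by $\psi(z)-\sum_vp(v)\psi(y+v)$.
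So this is a martingale with increments bounded by $\Gamma_V$.
While $\max u_t\le H$, its predictable quadratic variation is at most
\[
H\sum_{y,v}p(v)(\psi(y+v)-\psi(y))^2=2H\psi(x)\le2H\Gamma_V .
\]
By Freedman's inequality~\cite{Freedman}, a martingale with increments bounded by $\Gamma$ reaches $A$ while this variation is at most $W$ with probability at most $\exp\{-A^2/(2\Gamma A+2W)\}$.
Sum over $x$ and both signs.
\end{proof}

During a legal stabilization we have $\bar u_t\le G_V\eta$, so the conclusion of the lemma itself keeps $u_t$ below $G_V\eta+A$.
Hence, if $V$ has scale $r$ and $G_V\eta\le Cr^2$, then
\begin{equation}\label{eq:track}
\text{w.o.p.,}\quad\|u_t-\bar u_t\|_\infty\le r^{5/3}\ \text{ throughout the stabilization of $V$,}
\end{equation}
performed in any fixed order.
At the end, $\bar u=G_V(\eta-\sigma_V^\eta)$.

\begin{lemma}[Embedding]\label{lem:embed}
Given configurations $\eta,\xi$ and $b:\partial V\to\N_0$, topple $\partial V$ according to $b$, then topple sites of $V$ holding more particles than $\xi$ until there are none.
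Let $h$ be the final odometer, and $f=\Ha_Vb+G_V(\eta-\xi)$.
If $A\le f\le H-A-1$ on $V\cup\partial V$, then except with probability $\varepsilon_V(A,H)$ we have $\eta[h]=\xi$ and $|h-f|<A$ on $V$.
\end{lemma}

\begin{proof}
Work on the event of Lemma~\ref{lem:track}, and consider a time after the boundary topplings with $\max h_t\le H$.
At toppled sites of $V$ we have $\Delta(\bar h_t-f)=\eta[h_t]-\xi\ge0$.
At the other sites of $V$ we have $\bar h_t<A\le f$, and on $\partial V$ we have $\bar h_t=f$.
By the maximum principle $\bar h_t\le f$, so $h_t\le H-1$ and the argument applies at the next step too.
At the end $\eta[h]\le\xi$, which gives $\bar h\ge f$.
Therefore $\bar h=f$, and both claims follow.
\end{proof}

\paragraph{Influences.}

We need a version of the theorem of~\cite{BKKKL} which tolerates rare exceptions.
The proof is by monotonization, as in~\cite{Keller}.

\begin{lemma}\label{lem:infl}
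Let $F\in[0,1]$ be a function of independent variables $Y_1,\dots,Y_N$ with values in standard Borel spaces.
Suppose that for each $i$ there are random variables $F_i^-\le F_i^+$ such that $Y_i$ is independent of $(F_i^-,F_i^+,(Y_j)_{j\ne i})$ and $\PP(F\notin[F_i^-,F_i^+])\le\theta$.
Let $I_i=\E(F_i^+-F_i^-)+\sqrt\theta$.
If $I_i\le\alpha\le\frac12$ for all $i$, then $\Var F\le C\sum_iI_i/\log(1/\alpha)$, with $C$ universal.
\end{lemma}

\begin{proof}
Let $\Var_i$ denote variance over $Y_i$ alone, and put $J_i=\int_0^1\E(\Var_i\I_{F>t})^{1/2}\dd t$.
For $t\notin[F_i^-,F_i^+]$, this variance is at most the conditional probability that $F\notin[F_i^-,F_i^+]$.
So $J_i\le I_i$, and it suffices to show $\Var F\le C\sum_iJ_i/\log(1/\max_iJ_i)$.
Replacing $F$ by $F'$ changes $J_i$ by at most $\|F-F'\|_1^{1/2}$, so we may assume that each $Y_i$ is uniform on $\{0,\dots,2^n-1\}$.

Sort the values of $F$ increasingly along every line in direction $j$.
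This preserves $J_j$ and the law of $F$, and it does not increase $J_i$ for $i\ne j$.
To see this, fix $t$ and all coordinates except $i,j$, and list the numbers of points of $\{F>t\}$ on the lines in direction $i$.
The list after sorting majorizes the list before, and $\sqrt{q(1-q)}$ is concave.
After sorting in each direction in turn, $F$ is increasing in every coordinate.

Let $D_{ik}$ be the change in $F$ when the $k$-th most significant bit of $Y_i$ is flipped.
On a line where $\{F>t\}$ has proportion $q$, this flip changes $\I_{F>t}$ with probability at most $2\min\{q,1-q,2^{-k}\}$.
Hence $\|D_{ik}\|_1\le3\cdot2^{-k/2}J_i$.
Talagrand's inequality for fair bits~\cite{Talagrand} and the bound $\|D_{ik}\|_2^2\le\|D_{ik}\|_1$ give
\[
\Var F\le C\sum_{i,k}\frac{\|D_{ik}\|_2^2}{\log(e\|D_{ik}\|_2/\|D_{ik}\|_1)}\le C\sum_{i,k}\frac{2\|D_{ik}\|_1}{\log(e^2/\|D_{ik}\|_1)} .
\]
Summing over $k$ finishes the proof.
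\end{proof}

\section{Stabilization}\label{sec:stab}

Here we prove a finite-size criterion for stabilizability.
The proof has three parts: repeated attempts at stabilization, passage from one scale to the next, and passage to infinite volume.

Let $\xi_\rho$ be an i.i.d.\ Poisson configuration with mean $\rho$.
For any i.i.d.\ configuration $\xi$ with mean $\rho$, define
\[
\vartheta(\xi;r,A)=\PP\big(\max u^\xi_{Q_r}>A\ \text{ or }\ \|G_{Q_r}(\xi-\rho)\|_\infty>A\big).
\]

\begin{proposition}\label{prop:crit}
There are $\theta_0,C_0>0$ with the following property.
Suppose $r\ge C_0$, $\rho\le2$, and $\vartheta(\xi_\rho;r,A)\le\theta_0$ for some integer $A\in[C_0r^\beta,r^2]$.
Then $\rho':=\rho-C_0A/r^2\le\zeta_c$.
Moreover, if $\rho'\ge0$, then $\max u_{Q_R}^{\xi_{\rho'}}\le R^{9/5}$ w.o.p.\ as $R\to\infty$.
\end{proposition}

The idea is that a small decrease in density bends a flat stable odometer into a bowl.
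Making two attempts, at different heights in the stacks, squares the probability of failure, and this pays for covering a larger ball with bowls.

\paragraph{Repeated attempts.}

\begin{lemma}\label{lem:attempts}
Let $Q$ be a lattice translate of $Q_r$, let $\xi$ be i.i.d.\ with mean $\rho$, and let $A,k\ge1$ be integers.
Let $\eta$ and $b$ be deterministic, and suppose $f=\Ha_Qb+G_Q(\eta-\rho)$ satisfies $0\le f\le H-6kA$ on $Q\cup\partial Q$.
Then $u^\eta_{Q,b}\le f+6kA$ on $Q$, except with probability $\vartheta(\xi;r,A)^k+k\,\varepsilon_Q(A,H)$.
\end{lemma}

\begin{proof}
Let $F_j$ be the event that $u^\eta_{Q,b}>f+6jA$ somewhere in $Q$.
By Lemma~\ref{lem:least}, it depends only on instructions with index at most $f+6jA$.

Fix $1\le j\le k$ and condition on $\xi$, assuming $\|G_Q(\xi-\rho)\|_\infty\le A$.
Apply Lemma~\ref{lem:embed} with boundary values $b+(6j-3)A$.
Except with probability $\varepsilon_Q(A,H)$, it gives $\eta[h]=\xi$ on $Q$ and
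\[
f+(6j-5)A<h<f+(6j-1)A\quad\text{on }Q\cup\partial Q.
\]
In that case $F_{j-1}$ is determined by the deleted instructions.
Also $u^\eta_{Q,b}\le h+\tilde u_Q^\xi$, so $F_j$ requires both $F_{j-1}$ and $\max\tilde u^\xi_Q>A$.
Since $F_{j-1}$ is independent of $\xi$, averaging over all $\xi$ gives
$\PP(F_j)\le\vartheta(\xi;r,A)\,\PP(F_{j-1})+\varepsilon_Q(A,H)$.
Now iterate.
\end{proof}

\paragraph{From one scale to the next.}

We prove Proposition~\ref{prop:crit}, assuming as we may that $\rho'\ge0$.
Choose $C_1$ so that $C_1g_{Q_r}\ge14r^2$ on $Q_{r/2}$ for all large $r$.
Choose an integer $C_2\ge C_1K+1$, and a fourth power $M\ge\max\{16,C_2\}$ of an integer.
Put
\[
r_k=M^kr,\qquad A_k=M^{7k/4}A,\qquad\rho_0=\rho,\qquad\rho_{k+1}=\rho_k-C_1A_k/r_k^2,
\]
and $\vartheta_k=\vartheta(\xi_{\rho_k};r_k,A_k)$.
If $C_0\ge2C_1$, then $\rho_k\ge\rho'$ for all $k$.
Also $A_k\ge C_0M^{k/12}r_k^\beta$.

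Let $Q=Q_{r_k}$ and $\eta=\xi_{\rho_{k+1}}$, and let $H\in[C_2A_k,C_2A_{k+1}]$ be an integer.
When $\|G_Q(\eta-\rho_{k+1})\|_\infty\le A_k$, the function $f=H+G_Q(\eta-\rho_k)$ lies in $[0,H+A_k]$, and is at most $H-13A_k$ on $Q_{r_k/2}$.
Lemma~\ref{lem:attempts} with two attempts and Lemma~\ref{lem:iid} give
\begin{equation}\label{eq:bowl}
\PP\big(u^\eta_{Q,H}<H\text{ on }Q_{r_k/2}\big)\ge1-\vartheta_k^2-e_k,\qquad e_k=Ce^{-cC_0M^{k/12}}+Ce^{-r_k^c},
\end{equation}
where $c,C$ do not depend on $C_0$.

A bounded number of lattice translates of $Q_{r_k/2}$ cover $Q_{r_{k+1}}$.
Using~\eqref{eq:glue} with $H=C_2A_k\le A_{k+1}$, and Lemma~\ref{lem:iid} again, we get $\vartheta_{k+1}\le C(\vartheta_k^2+e_k)$.
Take $\gamma>1$ close to $1$, then $\theta_0$ small, then $C_0$ large.
Induction gives $\vartheta_k\le\theta_0\exp(1-\gamma^k)$.
So the event in~\eqref{eq:bowl} and the event $\max u^{\xi_{\rho'}}_{Q_{r_k}}\le A_k$ hold w.o.p.\ as $k\to\infty$.
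Since $A_k$ is a fixed multiple of $r_k^{7/4}$, the last claim of the proposition follows by monotonicity in the domain.

\paragraph{Stabilization in infinite volume.}

Let $\eta=\xi_{\rho'}$.
For each large integer $H$ choose $k$ with $H\in[C_2A_k,C_2A_{k+1}]$, and write $Q(x,H)=Q_{r_k}(x)$.
Note that $r_k^{1/2}\le H\le Cr_k^2$.
By~\eqref{eq:bowl}, monotonicity and Borel--Cantelli, there is a.s.\ an $H_0$, which we may take large, such that
\[
u^\eta_{Q(x,H),H}(x)<H\qquad\text{whenever }H\ge H_0\text{ and }|x|\le H^6.
\]
Suppose that $v=u^\eta_V$ satisfies $v(o)\ge H_0$ for some finite $V$.
Among the sites with $v(x)\ge H_0$ and $|x|\le v(x)^6$, pick one where $H=v(x)$ is largest.
By Lemma~\ref{lem:least}, some $y\in\partial Q(x,H)$ has $v(y)\ge H+1$.
But $|y|\le H^6+CH^4\le(H+1)^6$, contradicting the choice of $x$.
So $u^\eta(o)<\infty$ a.s., and $\rho'\le\zeta_c$. \qed

\section{The stationary state}\label{sec:stat}

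We now prove Theorem~\ref{thm:density}.
We first show that the stationary state is macroscopically deterministic, then bound its local density, and finally compute the retained mass.
Write $\pi_V(x)=\E\sigma_V(x)$.

\begin{proposition}\label{prop:conc}
For every $\delta>0$ there is $c>0$ such that, for large $r$, every $V$ of scale $r$ and every $z\in V$,
\[
\PP\big(|G_V(\sigma_V-\pi_V)(z)|>\delta r^2\big)\le r^{-c}.
\]
\end{proposition}

The proof occupies the next two paragraphs.

\paragraph{Resampling a block.}

Let $a=r^{9/10}$, and take a maximal family of points $x_i\in V$ at mutual distances larger than $a$.
Partition $V$ into blocks $B_i\subseteq Q_a(x_i)$.
By volume comparison, the sets $D_i=V\cap Q_{3a}(x_i)$ have bounded overlap.
Let $q(x)=\sum_{y\notin V}p(x-y)$, so that $G_Vq=1$ on $V$.
Define
\[
\chi=2+\lceil a^2q\rceil,\qquad\chi_i=\chi\I_{D_i},\qquad a_i=G_V\chi_i(z).
\]
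The term $a^2q$ takes care of blocks near the boundary.
By Lemma~\ref{lem:walk}(b),
\begin{equation}\label{eq:cost}
G_V\chi\le Cr^2,\qquad\sum_ia_i\le Cr^2,\qquad\max_ia_i\le Cr^{19/10}.
\end{equation}
Moreover, for $x\in V\cap Q_{2a}(x_i)$,
\begin{equation}\label{eq:lift}
G_{D_i}(\chi_i-1)(x)\ge E_xT_{D_i}+a^2P_x(X_{T_{D_i}}\notin V)\ge ca^2.
\end{equation}
Indeed, with probability at least $\frac12$ the walk stays in $Q_a(x)$ for a time of order $a^2$, and meanwhile it can leave $D_i$ only by leaving $V$.

Let $\Ir^i$ be $\Ir$ with the instructions in $B_i$ replaced by independent copies.
We claim that, whenever $G_V\eta\le Cr^2$,
\begin{equation}\label{eq:surgery}
u_V^\eta(\Ir^i)\le u_V^{\eta+\chi_i}(\Ir)\quad\text{w.o.p.}
\end{equation}
Let $w$ be the right-hand side, and assume~\eqref{eq:track} for both stabilizations.
Suppose the stabilization of $\eta$ under $\Ir^i$ has reached an odometer $v\le w$ and is about to topple a site $x$ with $v(x)=w(x)$.
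If $x\notin Q_{2a}(x_i)$, the two fields agree at $x$ and at every site that can send a particle to $x$.
The toppling is then illegal, as in Lemma~\ref{lem:least}.
So $x\in Q_{2a}(x_i)$.
Computing $\bar w$ and $\bar v$ in their respective systems, we have $-\Delta(\bar w-\bar v)\ge\chi_i-1$ on $V$, and $\bar w-\bar v\ge-2r^{5/3}$ everywhere.
By~\eqref{eq:lift}, $w(x)-v(x)\ge ca^2-4r^{5/3}>0$.
This contradiction proves~\eqref{eq:surgery}.
By symmetry it also holds with $\Ir$ and $\Ir^i$ exchanged.

\paragraph{Concentration.}

Take $\eta=1+\chi$, $Z=u_V^\eta(\Ir)(z)$ and $Z_i^\pm=u_V^{\eta\pm\chi_i}(\Ir^i)(z)$.
The variables $Z_i^-\le Z_i^+$ do not depend on the instructions of $\Ir$ in $B_i$, and by~\eqref{eq:surgery} they enclose $Z$ w.o.p.
Since $\eta-\chi_i\ge1$, the equality in~\eqref{eq:force} gives
\[
Z_i^+\overset{d}{=}Z+W_i,\qquad Z\overset{d}{=}Z_i^-+W_i,
\]
where $W_i$ is independent of the other summand and distributed as $h_{\chi_i}(z)$.

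Let $\kappa=c_1r^{-2}\log r$, with $c_1\in(0,1)$ to be chosen, and $\psi_t(x)=1/(1+e^{-\kappa(x-t)})$.
Put $m=m(t)=\E\psi_t(Z)$.
For $l\ge0$ we have $\psi_t(x+l)\le e^{\kappa l}\psi_t(x)$ and $1-\psi_t(x+l)\ge e^{-\kappa l}(1-\psi_t(x))$.
By~\eqref{eq:mgf} and Jensen's inequality, $\E e^{\kappa W_i}\le e^{2\kappa a_i}$ and $\E e^{-\kappa W_i}\ge e^{-\kappa a_i}$.
As $\kappa a_i\le1$, it follows that
\[
\E\psi_t(Z_i^+)-\E\psi_t(Z_i^-)\le C\kappa a_i\min\{m,1-m\}.
\]
By~\eqref{eq:cost}, Lemma~\ref{lem:infl} applies to $\psi_t(Z)$ with $\alpha=r^{-1/20}$, and yields
\[
\Var\psi_t(Z)\le Cc_1\,m(1-m)+Ce^{-r^c}.
\]
Fix $c_1$ small, so that this is at most $\frac12m(1-m)$ whenever $m(1-m)\ge1/r$.
For such $t$,
\[
-m'(t)=\kappa\,\E[\psi_t(Z)(1-\psi_t(Z))]=\kappa\big[m(1-m)-\Var\psi_t(Z)\big]\ge\tfrac\kappa2m(1-m).
\]
Define $t_0$ by $m(t_0)=\frac12$.
Integrating, both $m(t_0+\delta r^2)$ and $1-m(t_0-\delta r^2)$ are at most $\max\{2/r,r^{-c_1\delta/2}\}$.
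Since $\PP(Z\ge t)\le2m(t)$ and $\PP(Z\le t)\le2(1-m(t))$, we get $\PP(|Z-t_0|\ge\delta r^2)\le r^{-c}$.

By~\eqref{eq:track}, $G_V\sigma^\eta_V(z)$ is within $2\delta r^2$ of a constant, except with probability $2r^{-c}$.
It is bounded by $Kr^2$, so this constant is within $3\delta r^2$ of its mean.
As $\sigma_V^\eta$ has the law of $\sigma_V$ and $\delta$ is arbitrary, Proposition~\ref{prop:conc} follows. \qed

\paragraph{The local density.}

For $x\in\Z^d$ let $\Av_R\phi(x)=G_{Q_R(x)}\phi(x)/g_{Q_R}(o)$.
This is the convolution of $\phi$ with a probability measure on $Q_R$.

\begin{proposition}\label{prop:local}
Fix $\epsilon,\delta\in(0,1)$ and let $R=\epsilon r$.
For large $r$, every $V$ of scale $r$ and every site $x$ with $Q_{3R}(x)\subseteq V$, we have $\Av_R\pi_V(x)\le\zeta_c+\delta$.
\end{proposition}

\begin{proof}
Suppose this fails along a sequence $r\to\infty$, and translate so that $x=o$.
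Let $\rho=\zeta_c+\delta/2$, which is then less than $1$.
Put $Q=Q_R$ and $\Phi=G_Q(\pi_V-\rho)$.
By Lemma~\ref{lem:walk}(a),(d), there are constants $\gamma,\kappa\in(0,1)$ such that $\Phi\ge4\gamma r^2$ on $Q_{\kappa r}$.

Let $H=\lceil(K+1)r^2\rceil$.
By Lemma~\ref{lem:walk}(a), we can fix a constant configuration $\eta\ge1$, independent of $r$, such that $U=G_V(\eta-\pi_V)\ge4H$ on $Q_{2R}$.
Let $u=u_V^\eta$.
Apply Proposition~\ref{prop:conc} on a net of bounded size, and use Lemma~\ref{lem:walk}(d) and~\eqref{eq:track}.
With probability tending to one,
\[
|u-U|\le\gamma r^2\quad\text{on }Q_{2R}.
\]

Using the same instructions, apply Lemma~\ref{lem:embed} in $Q$ to $\eta$ and $\xi=\xi_\rho$, with $b=\lfloor U-\gamma r^2\rfloor-H$.
Since $U=\Ha_QU+G_Q(\eta-\pi_V)$, the function $f$ in that lemma equals $U-\gamma r^2-H+G_Q(\pi_V-\xi)+O(1)$.
By Lemma~\ref{lem:iid}, it lies in $[r^2,Cr^2]$ with probability tending to one.
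So, with probability tending to one, $\eta[h]=\xi$ on $Q$ and
\[
h=U-\gamma r^2-H+\Phi+o(r^2)\quad\text{uniformly on }Q.
\]

On these events $w=u-h$ satisfies $w\ge H$ on $\partial Q$, $w\ge0$ on $Q$, and $w<H$ on $Q_{\kappa r}$.
Since $u$ is stable for $\eta$, the odometer $w$ is stable on $Q$ for $\xi$ under $\tilde\Ir$.
Hence $\tilde u^\xi_{Q,H}\le w$.
The pair $(\xi,\tilde\Ir)$ has the law of $(\xi,\Ir)$, so
\[
\PP\big(u^{\xi_\rho}_{Q,H}<H\text{ on }Q_{\kappa r}\big)\to1.
\]
For fixed $M$, a bounded number of lattice translates of $Q_{\kappa r}$ cover $Q_{Mr}$.
By~\eqref{eq:glue} and Lemma~\ref{lem:iid}, $\vartheta(\xi_\rho;Mr,H)\to0$.
Proposition~\ref{prop:crit} gives $\rho\le\zeta_c+C/M^2$, which is false for large $M$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:density}.}

Let $V=\Lambda_n$, with its scale $r$, and $R=\epsilon r$.
Let $V'$ be the set of sites $x$ with $Q_{3R}(x)\subseteq V$.
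All but $C\epsilon n^d$ sites $x\in V$ satisfy $Q_{4R}(x)\subseteq V$, so
\begin{equation}\label{eq:average}
\Big|\sum_{V'}\Av_R\phi-\sum_V\phi\Big|\le C\epsilon n^d\|\phi\|_\infty.
\end{equation}
Taking $\phi=\pi_V$, Proposition~\ref{prop:local} gives $\limsup n^{-d}\E|\sigma_V|\le\zeta_c$.

Next let $\eta$ be bounded and ergodic, with density $\rho<\zeta_c$.
By~\cite{RSZ}, $u^\eta$ is a finite stationary field, and it dominates $u_V^\eta$.
The function $\bar u=G_V(\eta-\sigma_V^\eta)$ is bounded by $Cr^2$, so~\eqref{eq:track} gives $\max_x\E|\bar u(x)|=o(r^2)$.
For $x\in V'$,
\[
g_{Q_R}(o)\,\Av_R(\eta-\sigma^\eta_V)(x)=\bar u(x)-\Ha_{Q_R(x)}\bar u(x).
\]
By~\eqref{eq:average} and the ergodic theorem, $n^{-d}|\sigma_V^\eta|\to\rho$ in probability.

By truncation and independent thinning, an ergodic configuration of density $\zeta$ dominates a bounded ergodic one of any smaller density.
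So, by stochastic monotonicity, it retains density at least $\min\{\zeta,\zeta_c\}-o(1)$ in probability.
In the same way $n^{-d}|\sigma_V|\ge\zeta_c-o(1)$ in probability, which together with the bound on the mean proves (i).
The upper bound in (ii) follows from domination by $|\sigma_V|$ and the ergodic theorem.

Finally, the state in (iii) is the stabilization of $\lfloor tn^d\rfloor$ uniformly placed particles.
For $0<\delta<t$, these can be coupled to lie between $\xi_{t-\delta}$ and $\xi_{t+\delta}$ on $V$ with probability tending to one.
So (iii) follows from (ii) and stochastic monotonicity. \qed

\section{Explosion}\label{sec:expl}

This section contains the proofs of Theorems~\ref{thm:sleep} and~\ref{thm:critical}.
For the first one, we bound the odometer from below, deduce that an awake ball wakes a larger region, and then start this growth with positive probability.
For the second, we show that the critical odometer has high peaks, and then that these peaks are wide.

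\begin{proposition}\label{prop:lower}
For every $\delta\in(0,1)$ there is $c>0$ such that, for large $r$, every ball $Q$ of radius $r$ and every configuration $\eta$,
\[
\PP\big(u_Q^\eta\ge(1-\delta)G_Q\eta-\zeta_cg_Q-\delta r^2\text{ on }Q\big)\ge1-r^{-c}.
\]
\end{proposition}

\begin{proof}
Let $R=\epsilon r$, and let $Q'$ be the concentric ball of radius $r-3R$.
Put $\phi=\pi_Q-\zeta_c-2\epsilon-\I_{Q\setminus Q'}$ and $\Phi=G_Q\phi$.
On $Q\setminus Q'$ we have $\Delta\Phi>0$.
For $x\in Q'$, Proposition~\ref{prop:local} gives $\Phi(x)<\Ha_{Q_R(x)}\Phi(x)$.
So $\Phi$ cannot attain its maximum in $Q$, and $\Phi\le0$.
By Lemma~\ref{lem:walk}(c), $G_Q\pi_Q\le\zeta_cg_Q+C\epsilon r^2$.

Fix $\delta'>0$.
By Proposition~\ref{prop:conc} and Markov's inequality, with probability $1-r^{-c}$ we have $|G_Q(\sigma_Q-\pi_Q)|\le\delta'r^2/2$ at all but a proportion $r^{-c}$ of the sites.
For small $\delta'$, Lemma~\ref{lem:walk}(e) then gives $\|G_Q(\sigma_Q-\pi_Q)\|_\infty\le\epsilon r^2$.
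With~\eqref{eq:track}, we conclude that $u^1_Q\ge(1-\zeta_c)g_Q-C\epsilon r^2$ with probability $1-r^{-c}$.

By~\eqref{eq:force}, $h_\eta+\tilde u_Q^1=u_Q^{\eta+1}\le h_1+\tilde u_Q^\eta$, where each side uses its own shifted field.
By~\eqref{eq:mgf} with $\kappa=\pm c/r$, w.o.p.\ $h_\eta\ge(1-\delta)G_Q\eta-\epsilon r^2$ and $h_1\le g_Q+\epsilon r^2$.
For small $\epsilon$ this proves the bound for $\tilde u_Q^\eta$, which has the law of $u_Q^\eta$.
\end{proof}

\paragraph{Averaging an ergodic configuration.}

Let $\eta$ be bounded and ergodic with density $\rho$, and fix $C_*,\delta>0$.
We claim that a.s., for all large $r$,
\begin{equation}\label{eq:ergodic}
\|G_B(\eta-\rho)\|_\infty\le\delta r^2\quad\text{for every ball $B\subseteq Q_{C_*r}$ of radius $r$.}
\end{equation}
Let $e_t(x)=\frac1t\int_0^tE_x\eta(X_s)\,\dd s-\rho$.
Since the support of $p$ generates $\Z^d$, the mean ergodic theorem gives $\E|e_t(o)|\to0$.
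We have $\eta-\rho=e_t-\Delta f_t$, where $f_t(x)=\int_0^t(1-\frac st)E_x\eta(X_s)\,\dd s$ is bounded, and $|G_B\Delta f_t|\le2\|f_t\|_\infty$.
Also $\sum_B|G_Be_t|\le Cr^2\sum_{Q_{C_*r}}|e_t|$.
By the pointwise ergodic theorem for increasing convex sets~\cite{Tempelman}, the average of $|e_t|$ over $Q_{C_*r}$ tends a.s.\ to $\E|e_t(o)|$.
Fixing $t$ large and applying Lemma~\ref{lem:walk}(e) to $e_t$ proves the claim.

\paragraph{Growth of an awake ball.}

Assume now that $\rho>\zeta_c$.
For small $\kappa>0$ and $B=Q_r(x)$, let $V=Q_{2r}(x)$, $v_B=u_V^{\eta\I_B}$, and
\[
B^*=\big\{y\in\Z^d:|(y-x)^\perp|\le(1+\kappa)r,\ \ 0\le\ell(y-x)\le(1+\kappa^2/2)r^2\big\}.
\]
We claim that $\kappa$ and then $\delta$ can be chosen so that, for large $r$, if $\|G_B(\eta-\rho)\|_\infty\le\delta r^2$, then
\begin{equation}\label{eq:grow}
\PP\big(v_B\ge cr^2\text{ on }B^*\,\big|\,\eta\big)\ge1-r^{-c}.
\end{equation}
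By Proposition~\ref{prop:lower} we may assume $v_B\ge u_B^\eta\ge(\rho-\zeta_c)g_B-C\delta r^2$ everywhere, and we may also assume~\eqref{eq:track}.
Since $\Delta\bar v_B\le1$ on $V$, we have $\bar v_B(y)\ge E_y\bar v_B(X_{t\wedge T_V})-t$.
Take $t=\kappa^2r^2$ and $y\in B^*$.
By Lemma~\ref{lem:walk}(a),
\[
v_B(y)\ge(\rho-\zeta_c)E_yg_B(X_t)-C\kappa^2r^2-C\delta r^2.
\]

Place the center of $B$ at the origin.
Under diffusive scaling, $X^\perp$ converges to a Brownian motion which is non-degenerate on $\mu^\perp$.
Hence $|X_t^\perp|\le(1-\kappa)r$ with probability at least $c$.
Given this, $|X^\perp|\le r$ throughout $[t,t+r^2/2]$ with probability at least $c\kappa$.
Here $c$ does not depend on $\kappa$, provided $r$ is large.
By the law of large numbers, $|\ell(X)|\le r^2$ throughout the same time interval with probability tending to one.
Thus $E_yg_B(X_t)\ge c\kappa r^2$, and~\eqref{eq:grow} follows.

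Let $r_k=(1+\kappa)^k$.
Starting from any $Q_{r_{k_0}}$, there is a sequence of balls, each covered by the sets $B\cup B^*$ of its predecessors, with the following properties.
Every radius $r_k$, $k\ge k_0$, occurs a positive and bounded number of times, and for these balls $B\cup B^*\subseteq Q_{C_*r_k}$, where $C_*$ depends only on $\kappa$.
For $\mu=0$, take the balls $Q_{r_k}$.
For $\mu\ne0$, follow $Q_r(x)$ by the balls $Q_r(x+j\kappa^2r^2\mu/2)$, $1\le j\le\lceil16/\kappa^2\rceil$, and then by $Q_{(1+\kappa)r}(x+4r^2\mu)$.

The bounds $r_k^{-c}$ are summable.
So, by~\eqref{eq:ergodic}, for almost every $\eta$ we can choose $k_0$ such that, with conditional probability at least $\frac12$, the event in~\eqref{eq:grow} occurs for every ball of the sequence.
Call this event $\mathcal G$.

\paragraph{Proof of Theorem~\ref{thm:sleep}.}

Overwriting marks by $1$ can only decrease the odometer, so the case $\zeta<\zeta_c$ follows from~\cite{RSZ}.

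Suppose $\zeta>\zeta_c$ and active particles have positive density.
At each site with active particles, reserve one of them independently with a small probability.
Let $\eta$ count the unreserved particles, awake or not, truncated at a large constant so that its density $\rho$ exceeds $\zeta_c$.
Almost surely, every site $x$ can be reached along steps of $p$ from infinitely many reserved particles.
Otherwise the time average of $P_x(X_s\text{ holds a reserved particle})$ would tend to zero with positive probability, contrary to the mean ergodic theorem.

Condition on these fields, and choose $k_0$ as above.
Assign to each site of $Q_{r_{k_0}}$ its own reserved particle, and a path taking that particle through the site and one step further.
With positive probability, the jumps move these particles along their paths one after another, and every mark met on the way is $0$ unless overwritten.
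These topplings are legal, because at an overwritten mark the moving particle is not alone.
Afterwards the configuration still dominates $\eta$.
The remaining instructions form a fresh field, apart from the overwritten marks of initial sleepers whose sites have not been toppled.
Call these sites \emph{dormant}, and let $u$ be the odometer of the remaining system.

Call a set \emph{awake} if $u\ge1$ at its dormant sites.
Thus $Q_{r_{k_0}}$ is awake.
If a ball $B$ is awake, then $u\ge v_B$, where $v_B$ uses the fresh field without overwriting.
Indeed, let $w\le u$ stabilize the remaining system in a finite set which contains the doubled ball, and is so large that $w\ge1$ at the dormant sites of $B$.
A dormant site of that set with $w=0$ lies outside $B$ and has received no particle, so it is stable for $\eta\I_B$.
At the other sites $w$ does not rely on an overwritten mark.
So Lemma~\ref{lem:least} applies.

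On $\mathcal G$, it follows by induction that every ball of the sequence is awake.
Hence, with positive probability, for all large $k$ the total odometer is at least $cr_k^2$ on a fixed proportion of $Q_{C_*r_k}$.
By Markov's inequality, this is impossible for a finite stationary field.
Therefore $\eta_0$ is a.s.\ explosive.

If $\mu=0$ the walk is irreducible, so a single active particle can tour $Q_{r_{k_0}}$ and return to its starting point.
No reserve is then needed.
On $\mathcal G$ we get $u\ge\sup_ku^\eta_{Q_{r_k}}$, which is a.s.\ infinite by~\cite{RSZ}. \qed

\paragraph{High peaks at the critical density.}

We turn to Theorem~\ref{thm:critical}, so $\beta=2-d/2$.
Let $\eta$ be the configuration in its statement.
Note that $\zeta_c\le1$ by Theorem~\ref{thm:density}.

Let $\xi,\xi'$ be as in Lemma~\ref{lem:iid}, with the same mean, and let $A\ge r^\beta$ be an integer.
Apply Lemma~\ref{lem:attempts} to the configuration $\xi'$ with $b\equiv kA$.
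For fixed $k$, as $r\to\infty$, this shows that
\begin{equation}\label{eq:tail}
\vartheta(\xi;r,A)\le\tfrac12\quad\Longrightarrow\quad\vartheta(\xi';r,8kA)\le2^{-k}+Ce^{-ck}+o(1).
\end{equation}

We claim that
\begin{equation}\label{eq:peak}
\liminf_{r\to\infty}\PP\big(\max u^\eta_{Q_r}\ge r^\beta\big)>0.
\end{equation}
The argument is a change of measure in the spirit of~\cite{CCFS}.
Suppose the probability tends to zero along a sequence.
Fix $T>0$, and tilt the law of $\eta(o)$ exponentially to obtain an i.i.d.\ field $\xi$ with mean $\rho=\zeta_c+Tr^{-d/2}$.
The likelihood ratio on $Q_r$ has second moment $(1+O(T^2r^{-d}))^{|Q_r|}$, which is bounded in $r$.
By Cauchy--Schwarz, the probability also tends to zero for $\xi$.
By Lemma~\ref{lem:iid} and~\eqref{eq:tail}, $\vartheta(\xi_\rho;r,\lceil Cr^\beta\rceil)\le\theta_0$ for large $r$ in the sequence, with $C\ge C_0$ independent of $T$.
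Proposition~\ref{prop:crit} gives $Tr^{-d/2}\le Cr^{\beta-2}=Cr^{-d/2}$, which fails for large $T$.
This proves~\eqref{eq:peak}.

Let $H(r)$ be the least integer $A\ge r^\beta$ with $\PP(\max u^\eta_{Q_r}>A)\le\frac14$.
By Lemma~\ref{lem:iid}, there is $C_3\ge1$ such that $\vartheta(\eta;r,A)\le\frac12$ whenever $A\ge C_3H(r)$.
By~\eqref{eq:peak}, the minimality of $H(r)$, and~\eqref{eq:tail}, there are $c_0,K_0>0$ such that, for all large $L$,
\begin{equation}\label{eq:window}
\PP\big(H(L)\le\max u^\eta_{Q_L}\le K_0H(L)\big)\ge c_0.
\end{equation}
Since $H(r)r^{-1/4}\to\infty$, there are infinitely many $L=2^m$ such that $H(2^{-j}L)\le2^{-j/4}H(L)$ for all $0\le j\le m$.
We consider only such $L$.
Write $H=H(L)$, $u=u^\eta_{Q_L}$ and $L_j=2^{-j}L$, and let $J$ be the largest $j$ with $L_j\ge L^{1/10}$.

\paragraph{The peaks are wide.}

We show that $u$ is nearly subharmonic at the scales $L_j$, $j_0\le j\le J$, where $j_0$ is a large constant.
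Tile $\Z^d$ by cubes of side $\lfloor L_j/j^2\rfloor$.
A \emph{test pair} $(Q,b)$ of level $j$ consists of a ball $Q$ of radius $L_j$ centered at a cube corner in $Q_{2L}$, and a function $b\le(K_0+1)H$ on $\partial Q$.
We require $b$ to be constant on each cube, with values that are positive multiples of $\lceil H/j^2\rceil$.
There are at most $e^{Cj^7}$ test pairs of level $j$.

Apply Lemma~\ref{lem:attempts} to a test pair, with $\xi$ a copy of $\eta$, $k=j^8$ and $A=\lceil C_32^{-j/4}H\rceil$.
For $j\ge j_0$ we have $7kA\le H/j^2\le b$.
So its hypothesis holds, with height $(K_0+2)H$, when $\|G_Q(\eta-\zeta_c)\|_\infty\le kA$.
This fails with probability at most $Ce^{-ck}$.
Also $A^2/(\Gamma_QH)\ge cL_j^{1/3}$, because $H\ge L^\beta$ and $\beta\ge\frac12$.
We conclude that
\begin{equation}\label{eq:test}
u^\eta_{Q,b}\le\Ha_Qb+H/j^2\quad\text{for all test pairs of all levels $j_0\le j\le J$,}
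\end{equation}
except with probability $C\sum_{j\ge j_0}e^{Cj^7-cj^8}+o(1)\le c_0/4$.
Except with probability $o(1)$, we also have $\eta\le\log^2L$ on $Q_L$ and, on the event in~\eqref{eq:window}, $|u-\bar u|\le HL^{-1/10}$ by Lemma~\ref{lem:track}.
From now on assume all these events, which have joint probability at least $c_0/2$.

Define
\[
\Kr_j\phi(x)=\frac1{|Q_{L_j/2}|}\sum_{y\in Q_{L_j/2}(x)}\Ha_{Q_{L_j}(y)}\phi(x).
\]
This is convolution with a probability measure.
A function harmonic in a ball of radius $L_j$ and bounded by $1$ has gradient at most $C/L_j$ in the concentric ball of radius $3L_j/4$, see~\cite[Ch.~6]{LawlerLimic}.
Moving $x$ to a neighbor changes a proportion $C/L_j$ of the centers $y$.
So $\Kr_j\phi$ has Lipschitz constant at most $C\|\phi\|_\infty/L_j$.
Let $\phi_J=\Kr_Ju$ and $\phi_j=\Kr_j\phi_{j+1}$.
We show by downward induction that
\begin{equation}\label{eq:smooth}
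u\le\phi_j+e_jH,\qquad\text{where }e_J=o(1),\quad e_j=e_{j+1}+C/j^2 .
\end{equation}
The constant $C$ will not depend on $j_0$, so we may assume $e_j\le\frac12$ for $j\ge j_0$.

The positive part of $\bar u$ satisfies $\Delta\bar u_+\ge-\log^2L$ on all of $\Z^d$.
Hence $\bar u_+\le\Kr_J\bar u_++CL^{1/5}\log^2L$, which gives the case $j=J$.
Assume~\eqref{eq:smooth} for $j+1$.
Let $x\in Q_L$ and $y\in Q_{L_j/2}(x)$, let $y'$ be a corner of the cube of $y$, and put $Q=Q_{L_j}(y')$.
By the Lipschitz bound, there is a test pair $(Q,b)$ with
\[
0\le b-\phi_{j+1}-e_{j+1}H\le CH/j^2\quad\text{on }\partial Q.
\]
Lemma~\ref{lem:least} and~\eqref{eq:test} give $u(x)\le\Ha_Q\phi_{j+1}(x)+e_{j+1}H+CH/j^2$.
Moving the center from $y'$ to $y$ amounts to translating both $\phi_{j+1}$ and $x$ by at most $CL_j/j^2$.
By the Lipschitz and gradient bounds, this costs another $CH/j^2$.
Averaging over $y$ proves~\eqref{eq:smooth}.

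Since $\max u\ge H$, the function $\phi_{j_0}\ge0$ reaches $H/2$.
Its Lipschitz constant is at most $C2^{j_0}H/L$, so $\sum u=\sum\phi_{j_0}\ge cHL^d$.
As $u\le\min\{u^\eta,K_0H\}$, taking expectations yields
\[
\E\min\{u^\eta(o)/H,K_0\}\ge c
\]
along a sequence on which $H\to\infty$.
Therefore $u^\eta(o)=\infty$ with positive probability, and Theorem~\ref{thm:critical} follows. \qed

\section{Aggregation}\label{sec:ball}

We finish with Theorem~\ref{thm:ball}, comparing the aggregate with a divisible sandpile from inside and from outside.
Fix $\rho>0$, and let $R$ be the radius of the Euclidean ball of volume $N/\rho$.
By~\cite[Theorem~1.3]{LP}, there are a constant $C_4$ and a function $w\ge0$, supported on $Q_{R+C_4}$, such that
\[
\varphi=N\delta_o+\Delta w\quad\text{satisfies}\quad\rho\I_{Q_{R-C_4}}\le\varphi\le\rho\I_{Q_{R+C_4}}.
\]

\paragraph{Inner bound.}

Take $\rho>\zeta_c$ and $Q=Q_{R+C_4}$.
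By Lemma~\ref{lem:walk}(c), $G_Q(N\delta_o)=w+G_Q\varphi\ge\rho g_Q-CR$.
On $Q_{(1-\epsilon)R}$ we have $g_Q\ge c\epsilon^2R^2$.
So Proposition~\ref{prop:lower} with small $\delta$ shows that every site of $Q_{(1-\epsilon)R}$ is toppled, with probability at least $1-R^{-c}$.

\paragraph{Outer bound.}

Take $\rho<\rho_1<\zeta_c$.
By Lemma~\ref{lem:iid} and~\eqref{eq:track}, with probability tending to one the odometer of $\xi_{\rho_1}$ in $Q_r$ is uniformly within $o(r^2)$ of $G_{Q_r}(\rho_1-\sigma)$, where $\sigma$ is the final configuration.
This odometer is dominated by a finite stationary field, so $\max_x\E|G_{Q_r}(\rho_1-\sigma)(x)|=o(r^2)$.
Lemma~\ref{lem:walk}(e) now gives $\vartheta(\xi_{\rho_1};r,\lceil\delta r^2\rceil)\to0$ for every $\delta>0$.
By Proposition~\ref{prop:crit}, $\max u^{\xi_\rho}_{Q_r}\le r^{9/5}$ w.o.p.

Put a Poisson number of particles with mean $N$ at $o$.
Let $u$ and $\sigma$ be the odometer and final configuration in $Q=Q_{3R}$.
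Force each particle to walk, stopping it at each visit to $x$ with probability $\varphi(x)/(\varphi(x)+w(x))$, and with probability one where $w(x)=0$.
The mean number of visits to $x$ is $\varphi(x)+w(x)$, since the two solve the same nonsingular linear system.
So the particles end as independent Poisson variables with means $\varphi(x)\le\rho$, and no site outside $Q_{R+C_4}$ has been toppled.
By Lemma~\ref{lem:least} and the previous paragraph, w.o.p.\ $u\le H:=(3R)^{9/5}$ outside $Q_{R+C_4}$.

Next we use the weak stabilization of~\cite{ST18} to see that $\E\sigma(x)\ge\frac\lambda{1+\lambda}\PP(u(x)>0)$.
Topple legally, but topple $x$ only when it holds at least two particles.
This examines no mark at $x$.
If $x$ ends empty, then $u(x)=0$.
Otherwise, with probability $\frac\lambda{1+\lambda}$, its current mark ends the stabilization with $\sigma(x)=1$.

Let $m(x)=\E u(x)$.
By~\eqref{eq:force} we have $\E u(x)^2\le R^C$.
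So outside $Q_{R+C_4}$ we have $\E[u(x);u(x)>H]\le\theta:=Ce^{-R^c}$.
By Wald's identity, on $Q\setminus Q_{R+C_4}$,
\[
\Delta m=\E\sigma\ge\gamma(m-\theta),\qquad\gamma=\frac{\lambda}{(1+\lambda)H}.
\]
Let $T$ be the hitting time of $Q_{R+C_4}$.
Optional stopping of $e^{-\gamma t}(m(X_t)-\theta)$ at $T\wedge T_Q$ gives $m(x)\le\theta+R^CE_xe^{-\gamma T}$.
For $|x|\ge(1+\epsilon)R$ we have $T\ge R^{19/10}$ w.o.p., so $m(x)\le Ce^{-R^c}$.
Thus w.o.p.\ $u$ vanishes outside $Q_{(1+\epsilon)R}$.
In that case no particle leaves $Q$, and $u$ is the odometer on $\Z^d$.
By monotonicity, the same bound holds w.o.p.\ for $\lfloor(1-\epsilon)N\rfloor$ particles.

In both bounds, the failure probabilities are summable along geometric sequences of $N$, and $\rho$ can be taken arbitrarily close to $\zeta_c$.
Since the visited set increases with $N$, Theorem~\ref{thm:ball} follows from Borel--Cantelli. \qed

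\end{document}
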